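# An infinite simple group that is discrete in a Lie group

Claude

*Autonomous unpublished manuscript*

**Abstract:** For every $n\ge100$ we construct a Zariski dense discrete subgroup of $\mathrm{SL}_n(\mathbb H)$ generated by reflections. We show that it is simple as an abstract group.

## Introduction

Can an infinite discrete subgroup of $\mathrm{SL}_N(\mathbb R)$ be simple? Finitely generated linear groups are residually finite, so such a group must be infinitely generated. Higher rank lattices come close by Margulis' normal subgroup theorem [Ma], but they have many finite quotients. Cremaschi and Souto [CS] found an infinite discrete group of isometries of hyperbolic 3-space with no non-trivial finite quotient, but non-elementary discrete groups in rank one always have many normal subgroups [DGO]. To our knowledge no example was known in any connected Lie group. We prove:

**Theorem.** *For $n\ge100$ the group $\mathrm{SL}_n(\mathbb H)$ contains a Zariski dense discrete subgroup that is infinite and simple. In particular, $\mathrm{SL}_N(\mathbb R)$ contains an infinite simple discrete subgroup for every $N\ge400$.*

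Thus the conclusion of the normal subgroup theorem does not characterise lattices among Zariski dense discrete groups. We have not tried to optimise the dimension.

Our group is an increasing union of Anosov groups whose limit sets have controlled dimension. This scheme was used by Dey and Hurtado [DH] to build free groups with full limit set. The new point is that we impose relations. Given a suitable element $w$ of a prescribed normal subgroup, we adjoin reflections $r_0,r_1$ such that $r_0r_1$ has order three and $r_1$ commutes with $wr_0w^{-1}$. Killing $w$ then kills $r_0r_1$. To preserve discreteness we combine projective ping-pong [Ti] with the positivity familiar from linear reflection groups [Vi]. We use quaternions because their hyperplanes have real codimension four.

**Notation:** We fix $n\ge100$, the right vector space $V=\mathbb H^n$ over the quaternions, and the real algebraic group $G=\mathrm{SL}_n(\mathbb H)$. By $x\otimes\phi$ we denote the map $v\mapsto x\phi(v)$. A *reflection* is a map $r=1+x_r\otimes\phi_r$ with $\phi_r(x_r)=-2$. Dimensions of subspaces are quaternionic, while Hausdorff dimensions are real. *Generic* means outside a Lebesgue null set.

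## 1. Background

Let $s_1(g)\ge s_2(g)$ be the two largest singular values of $g$, and put $\kappa=s_2/s_1$ and $\Delta=s_1s_2$. Since $\Delta(g)^2=\|\wedge^4_{\mathbb C}g\|$, the function $\Delta$ is submultiplicative. We choose a unit vector $u_g$ and a unit covector $\eta_g$ with $\big\|g/\|g\|-u_g\otimes\eta_g\big\|=\kappa(g)$.

**Definition 1.1.** A finitely generated group $\Gamma<G$, with word length $|\cdot|$, is *sparse* if $\sum_\gamma e^{\epsilon|\gamma|}\kappa(\gamma)^{5/2}<\infty$ for some $\epsilon>0$.

Sparse groups are discrete, and in fact Anosov [KLP, BPS]. Let $\Lambda\subset\mathbb P(V)$ and $\Lambda^*\subset\mathbb P(V^*)$ be the sets of limits of $u_\gamma$ and $\eta_\gamma$ as $\gamma\to\infty$. Every limit of $\gamma/\|\gamma\|$ as $\gamma\to\infty$ has the form $\xi\otimes\eta$ with $[\xi]\in\Lambda$ and $[\eta]\in\Lambda^*$. The next lemma is a version of a bound in [PSW].

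**Lemma 1.2.** *If $\Gamma$ is sparse, then $\Lambda$ and $\Lambda^*$ have Hausdorff dimension at most $5/2$.*

*Proof.* For a generator $a$ we have $d(u_\gamma,u_{\gamma a})\le C\kappa(\gamma)$, and $\kappa$ decays exponentially in the word length. By a diagonal argument each $\xi\in\Lambda$ is the limit of $u_{\gamma_j}$ along a geodesic ray $(\gamma_j)$.

Put $r(\gamma)=e^{2\epsilon|\gamma|/5}\kappa(\gamma)$. Since $r(\gamma_j)\to0$, infinitely many $j$ satisfy $r(\gamma_j)=\max_{l\ge j}r(\gamma_l)$. For these, $d(u_{\gamma_j},\xi)\le C\sum_{l\ge j}\kappa(\gamma_l)\le C'r(\gamma_j)$. So $\xi$ lies in infinitely many balls $B(u_\gamma,C'r(\gamma))$, and $\sum r(\gamma)^{5/2}<\infty$. The argument for $\Lambda^*$ is dual. ∎

All our general position statements use the following fact.

**Lemma 1.3.** *Let $Y$ be a subset of a Euclidean space of Hausdorff dimension less than an integer $d$. Let $H(y,p)$ be smooth, and real affine in $p$. Suppose that for each $y\in Y$ the map $H(y,\cdot)$ has no zero or has real rank at least $d$. Then for generic $p$ the map $H(\cdot,p)$ has no zero in $Y$.*

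*Proof.* Near a zero, the equation $H=0$ determines $d$ coordinates of $p$ as smooth functions of $y$ and the other coordinates. Hence the bad $p$ form a set of less than full Hausdorff dimension. ∎

**Lemma 1.4 (Ping-pong).** *Let $\Gamma$ be sparse, let $0<c\le1$, and let $\delta$ be small in terms of $\Gamma$ and $c$. Let $\mathcal P$ be a family of elements of a finitely generated group $\Gamma'$, with $\Gamma<\Gamma'<G$. Suppose that $\sum_{p\in\mathcal P}e^{\epsilon|p|}\kappa(p)^{5/2}\le\delta$ for some $\epsilon>0$, and that $|\gamma u_p|,|\eta_p\gamma|\ge c\|\gamma\|$ for all $\gamma\in\Gamma$ and $p\in\mathcal P$.*

*Call a product $g=\gamma_kp_k\cdots\gamma_1p_1\gamma_0$, with $k\ge1$, admissible if*
$$|\eta_{p_{j+1}}(\gamma_ju_{p_j})|\ge c\|\gamma_j\|\qquad(0<j<k).$$
*For admissible $g$, the number $\kappa(g)$ and the projective distances $d(u_g,\gamma_ku_{p_k})$ and $d(\eta_g,\eta_{p_1}\gamma_0)$ tend to zero uniformly with $\delta$. If every element of $\Gamma'\setminus\Gamma$ is an admissible product, then $\Gamma'$ is sparse.*

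*Proof.* Rescale all factors to norm one. If $v=u_{p_j}q+e$ with $|e|\le c|q|/4$, then $p_{j+1}\gamma_jv=u_{p_{j+1}}q'+e'$ with $|q'|\ge c|q|/2$ and $|e'|\le2\kappa(p_{j+1})|q|$. Start from a unit vector $v_0$ with $|\eta_{p_1}\gamma_0v_0|\ge c$. By induction $|gv_0|\ge(c/2)^{k+1}$, and $gv_0$ is projectively close to $\gamma_ku_{p_k}$. Hence
$$\Delta(g)/|gv_0|^2\le(2/c)^{2k+2}\prod\kappa(\gamma_j)\prod\kappa(p_j).$$
The left side bounds both $\kappa(g)$ and $s_2(g)/|gv_0|$. This gives the claims on $\kappa(g)$ and $u_g$, and the claim on $\eta_g$ is dual. Raising to the power $5/2$ and summing with a small exponential weight gives a convergent geometric series. ∎

### 1.1. Clean subgroups

Call $F<G$ *small* if it is trivial, or is generated by one reflection, or by two reflections whose product has order two or three. Write $V=V^F\oplus V_F$, where $V^F$ is the fixed space and $V_F$ its invariant complement. Let $V_F^*$ be the annihilator of $V^F$. Each $g\in G$ induces a map $g_F:V^F\to V/V_F$.

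**Definition 1.5.** A small subgroup $F$ of a sparse group $\Gamma$ is *clean* if for some $c>0$
$$\|\gamma_F-\lambda1_F\|\ge c\|\gamma\|\qquad\text{for all }\gamma\in\Gamma\setminus F,\ \lambda\in\mathbb R.\tag{1}$$
A reflection is clean if the group it generates is clean.

Let $F$ be clean. We will use three consequences.

- The set $\Lambda$ misses $V_F$, and $\Lambda^*$ misses $V_F^*$.
- For $\gamma\notin F$ and generic $v\in V^F$ we have $\gamma v\notin v\mathbb H+V_F$. Indeed, a linear map preserving every line is a real scalar.
- Every small subgroup $E<F$ is clean. Outside $F$ the inequality is inherited. If $f\in F$ and $f_E=\lambda1_E$, then $\lambda=1$, and an invariant inner product shows that $f$ fixes $V^E$, so $f\in E$. In particular $-1\notin\Gamma$.

Up to the value of $c$, inequality (1) depends only on the double coset $F\gamma F$. We verify it with two tests.

**Lemma 1.6.** *An element $g$ satisfies (1), with a constant depending only on $c\in(0,1]$, in each of the following cases:*

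*(a) $u_g$ and $\eta_g$ are at distance at least $c$ from $V_F$ and $V_F^*$ respectively, and $\kappa(g)\le c^2/4$;*

*(b) there are a unit vector $v\in V^F$ and a unit covector $\psi$ vanishing on $V_F$ with $|\psi(gv)|\ge c\|g\|$ and $|\psi(v)|\le c/4$.*

*Proof.* Rescale so that $\|g\|=1$. The two largest singular values of $1_F$ equal $1$. In case (a), those of $g_F$ differ by at least $c^2/2$. In case (b), a bound $\|g_F-\lambda1_F\|\le c/4$ would give $|\lambda|\le2$ and then $|\psi(gv)|<c$. ∎

### 1.2. Adjoining a finite group

We use three finite reflection groups $F'$, each containing a small group $F$ as the stabiliser of a non-zero vector:
$$1<\mathbb Z/2\ \text{ on }\mathbb H,\qquad(\mathbb Z/2)^2<S_4\ \text{ on }\mathbb H^3,\qquad S_3<2.J_2\ \text{ on }\mathbb H^3.$$
The last is Cohen's reflection group $W(R)$, the double cover of the Hall–Janko group [Co, Wi]. It is quasisimple, so every non-central element normally generates it. That $S_3=G(3,3,2)$ is the stabiliser of a vector in $W(R)$ is shown in [BST, §7.2.2].

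**Proposition 1.7.** *Let $\Gamma$ be sparse and let $\mathcal F$ be a finite family of clean subgroups. Let $F<\Gamma$ be clean and of one of the three types above. There is a copy of $F'$ with $F<F'<G$ such that $\Gamma'=\langle\Gamma,F'\rangle$ is sparse and the members of $\mathcal F$ are clean in $\Gamma'$. If $F=1$, then $\Gamma'=\Gamma*F'$ and $F'$ is generated by a clean reflection.*

*Proof.* Choose a generic $v\in V^F$, and then a generic covector $\psi$ vanishing on $V_F+v\mathbb H$. By cleanness and Lemmas 1.2 and 1.3:

- $V_F+v\mathbb H$ misses $\Lambda$ and all $\gamma v$ with $\gamma\notin F$, and hence so does $\ker\psi$;
- no element of $\Lambda^*$ vanishes on $v$;
- $\gamma v\notin V_E$ and $\psi\gamma\notin V_E^*$ for all $\gamma\in\Gamma$ and $E\in\mathcal F$.

By compactness there is $c>0$ such that $|\gamma v|,|\psi\gamma|\ge c\|\gamma\|$ for all $\gamma$, and $|\psi(\gamma v)|\ge c\|\gamma\|$ for $\gamma\notin F$. Likewise the directions of $\gamma v$ and $\psi\gamma$ stay $c$ away from $V_E$ and $V_E^*$.

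Let $F'$ act on $V_F\oplus\mathbb H$, extending the action of $F$, so that $F$ is the stabiliser of $(0,1)$. Choose $\psi'$ vanishing on $V_F$ with $\psi'(v)=1$. For $R>0$ put
$$\iota(y,q)=y+Rvq,\qquad\pi(x)=\big(x_F,\ R\psi(x)+R^{-1}\psi'(x)\big),$$
where $x_F$ is the component of $x$ in $V_F$. Then $\pi\iota=1$, so $f\mapsto1+\iota(f-1)\pi$ embeds $F'$ in $G$ and extends the inclusion of $F$.

An element $f\notin F$ is sent to $R^2vq_f\otimes\psi+O(R)$, where $q_f$ is the last coordinate of $(f-1)(0,1)$. An invariant inner product shows that $q_f\ne0$. So for large $R$, Lemma 1.4 applies to $\mathcal P=F'\setminus F$, and every reduced word of $\Gamma*_FF'$ outside $\Gamma$ is admissible. Thus $\Gamma'$ is sparse. These words have $\kappa<1$, so $\Gamma'=\Gamma*_FF'$. Lemma 1.6(a) shows that $\mathcal F$ stays clean.

Finally let $F=1$ and $F'=\langle r\rangle$, so that
$$r=1-2v\otimes(R^2\psi+\psi').\tag{2}$$
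A non-trivial double coset of $F'$ contains either some $\gamma\in\Gamma\setminus\{1\}$ or a reduced word $\gamma_kr\cdots r\gamma_0$ with $\gamma_0,\gamma_k\neq1$. In the first case apply Lemma 1.6(b) to $\psi$ and a fixed vector of $r$ close to $v$. In the second apply Lemma 1.6(a), using $\psi(v)=0$ and $|\psi(\gamma_jv)|\ge c\|\gamma_j\|$ for $j=0,k$. ∎

## 2. Chains of reflections

Let $\Gamma$ be sparse. We use three large constants, chosen in this order: an absolute constant $D$, then $B$, then $R$. Constants $C_*$ are absolute, and constants $C_0$ are independent of $B$ and $R$. Other constants and the symbols $O(\cdot)$, $o(\cdot)$ may depend on $B$, and refer to $R\to\infty$.

Let $I$ be a graph whose components are lines or cycles of length at least $80$. Suppose that $\Gamma$ acts on $I$ with finite stabilisers and finitely many orbits, preserving the following data:

- a bipartition into *even* and *odd* vertices;
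- a label $\nu_{ik}\in\{0,1\}$ on each edge;
- for each odd $i$, an interval $J_i$ around $i$, each endpoint of which is at distance $4$ or $6$ from $i$.

Let $Z_i$ be $J_i$ without its endpoints if $i$ is odd, and the ball of radius one about $i$ if $i$ is even. A *cell* is a vertex or an edge. An ordered pair of cells $(\sigma,\sigma')$ is *near* if $\sigma$ meets $Z_i$ for some $i\in\sigma'$, and *far* otherwise.

Consider equivariant families of vectors $x_i$ and covectors $\bar\psi_i,\psi_i',\psi_i''$, independent of $B$ and $R$. Put
$$\psi_i=\bar\psi_i\ \ (i\text{ even}),\qquad\psi_i=B\bar\psi_i+\psi_i'\ \ (i\text{ odd}),\qquad\phi_i=R\psi_i+\psi_i''.$$
Let $\mathcal C_\sigma$ and $\mathcal C_\sigma^*$ be the sets of non-trivial non-negative combinations of the $x_i$, respectively the $\bar\psi_i$, with $i\in\sigma$.

**Definition 2.1.** These data form a *chain* if the following hold for all large $B$ and $R$.

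**(C1)** We have $\phi_i(x_i)=-2$. On each edge $\{i,k\}$ we have $\phi_i(x_k)=\nu_{ik}$, and both $x_i,x_k$ and $\bar\psi_i,\bar\psi_k$ are linearly independent.

**(C2)** Let $i$ be odd, let $i'$ be equal or adjacent to $i$, and let $k\in J_i$ be at distance $d\ge2$ from $i'$. Then $\psi_{i'}(x_k)$ is real. It lies in $[B,2B]$ if $i'=i$ and $k$ is an endpoint of $J_i$. Otherwise it lies in $D^{d-2}\cdot[1,1+D^{-2}]$, and it equals $D^{d-2}$ when $d\le3$.

**(C3)** If $(\sigma,\sigma')$ is far, then $\eta(x)\ne0$ for all $x\in\mathcal C_\sigma$ and $\eta\in\mathcal C^*_{\sigma'}$. For every cell $\sigma$, we also have $\eta(x)\neq0$ when $x\in\mathcal C_\sigma$, $[\eta]\in\Lambda^*$, and when $[x]\in\Lambda$, $\eta\in\mathcal C_\sigma^*$.

Fix a chain. By (C1) the $r_i=1+x_i\otimes\phi_i$ are reflections, and $r_ir_k$ has order $2+\nu_{ik}$ on each edge. Let $W$ be the Coxeter group with these relations. We use the same letters for its elements and for their images in $G$. Every element of $\Gamma'=\langle\Gamma,r_i:i\in I\rangle$ has the form $\omega\gamma$ with $\omega\in W$ and $\gamma\in\Gamma$.

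If the support of $f\in W$ is a cell $\sigma$, then $f=1+Xm\Phi$. Here $X$ has columns $x_i$ and $\Phi$ has rows $\phi_i$, for $i\in\sigma$. The matrix $m$ is the identity unless $\sigma$ is an edge $(i,k)$ with label $1$. In that case
$$m=\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad\begin{pmatrix}1&1\\1&1\end{pmatrix}\qquad\text{for}\quad f=r_kr_i,\quad r_ir_k,\quad r_ir_kr_i.$$
Let $\Psi$ be the matrix with rows $\psi_i$, for $i\in\sigma$.

Write $\omega\ne1$ as $f_k\cdots f_1$, with Coxeter lengths adding, by repeatedly removing a longest right factor supported on a cell. Denote the data of $f_j$ by $\sigma_j,X_j,m_j,\Phi_j,\Psi_j$. By maximality:

$(*)$ if a reduced word for $f_{j+1}$ ends in $r_i$, then $\sigma_j\cup\{i\}$ is not a cell.

**Proposition 2.2.** *If $B$ is large and then $R$ is large, $\Gamma'$ is sparse. Moreover, for $g=f_k\cdots f_1\gamma$ as above:*

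- *$\kappa(g)$ is small;*
- *$u_g$ is projectively close to a non-negative combination of the columns of $X_km_k$;*
- *$\eta_g$ is projectively close to a non-negative combination of the rows of $m_1\Psi_1\gamma$.*

*The errors tend to zero, uniformly in $g$, when $R\to\infty$ and then $B\to\infty$.*

The proof occupies the rest of this section. Choose representatives for the orbits of cells. For each cell $\sigma$ choose $h_\sigma\in\Gamma$ carrying its representative to $\sigma$, with $h_\sigma=1$ for the representatives themselves.

A *block* is a sequence $f_1,\dots,f_k$ satisfying $(*)$ in which $\sigma_1$ is a representative and all pairs $(\sigma_j,\sigma_{j+1})$ are near. Its *product* is $p=h_{\sigma_k}^{-1}f_k\cdots f_1$. Put $|v|_j=|h_{\sigma_j}^{-1}v|$. Consecutive norms are uniformly comparable.

Put $N_j=\Psi_{j+1}X_j$. By (C1) and (C2), each entry of $m_{j+1}N_j$ is zero or lies in $[1,C]$. By $(*)$ no row is zero. We sort the steps $f_j\to f_{j+1}$ into three kinds.

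- A step is *degenerate* if one of the two cells is a vertex, or if they meet. Then $N_j$ has only one row or only one non-zero column.
- A step is a *shift* if the cells are disjoint edges containing adjacent vertices. Order each edge as (back, front) in the direction of motion. Then $N_j=\left(\begin{smallmatrix}1&0\\D&1\end{smallmatrix}\right)$. The shift is *straight* if $m_{j+1}$ is lower triangular. From an edge there is one straight shift in each direction.
- Any other step is a *jump*. Then all entries of $N_j$ are positive.

Given $v_0$, write $v_j=f_j\cdots f_1v_0=v_{j-1}+X_jt^j$, where $t^j=m_j\Phi_jv_{j-1}$. Let $\mu_j$ and $M_j$ be the least and greatest moduli of the coordinates of $t^j$. The *angle* of $t^j$ is the angle between its coordinates in $\mathbb H=\mathbb R^4$, taken to be zero if there is only one coordinate.

We will use an elementary fact. Suppose that $q,q'\in\mathbb H$ make an angle $\theta\le\theta_0<\pi$. Take two non-negative combinations of them, in each of which the $q$-term accounts for a fraction at least $\alpha$ of the sum of the moduli. Both combinations lie in the sector spanned by $q,q'$, at angle at least $\alpha\sin\theta$ from $q'$. Hence
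$$\text{the angle between them is at most }(1-c\alpha)\theta,\qquad c=c(\theta_0)>0.\tag{3}$$

**Lemma 2.3.** *Suppose that $|v_0|_1=O(1)$, that $\mu_1$ and $M_1$ are comparable to $R$, and that $t^1$ has angle at most $1/B$. Then for large $R$, uniformly over all blocks and all $j$, the angle of $t^j$ is at most $1/B$ and*
$$M_j\le2\sqrt R\,\mu_j,\qquad|v_{j-1}|_j=O(R^{-1/2}\mu_j),\tag{4}$$
$$t^{j+1}_i=R\,(m_{j+1}N_jt^j)_i\,\big(1+O(R^{-1/2})\big).\tag{5}$$
*Call a shift long if $\rho=|t^j_{\rm front}|/|t^j_{\rm back}|\ge R^{1/8}$. For a long shift we also have*
$$|t^{j+1}_{\rm back}|\ge R|t^j_{\rm back}|,\qquad|t^{j+1}_{\rm front}|\ge R\big(|t^j_{\rm front}|+\tfrac D2|t^j_{\rm back}|\big).\tag{6}$$

*Proof.* We argue by induction on $j$. We have
$$t^{j+1}=Rm_{j+1}N_jt^j+O(M_j)+O(R|v_{j-1}|_j).$$
The errors are $O(\sqrt R\mu_j)$. The angle of $t^j$ is small, so each coordinate of the main term has modulus at least $\frac34R\mu_j$. This gives (5) and $\mu_{j+1}\ge R\mu_j/2$.

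For large $R$ we also have $|v_j|_{j+1}\le CM_j$, with $C$ independent of the implied constant in (4). So the second bound in (4) propagates with a fixed constant. It remains to bound the angle of $t^{j+1}$ and the ratio $M_{j+1}/\mu_{j+1}$.

Suppose first that the step is not a long shift. By the description of $N_j$, some coordinate of $t^j$ contributes a fraction at least $cR^{-1/8}$ to every coordinate of $m_{j+1}N_jt^j$. Thus $M_{j+1}/\mu_{j+1}=O(R^{1/8})$. By (3) and (5), the new angle is at most $(1-c'R^{-1/8})/B+O(R^{-1/2})\le1/B$.

Now suppose that the step is a long shift. The ratio $M/\mu$ is bounded initially and after every step other than a straight shift. After a straight shift, $|t_{\rm back}|=O(|t_{\rm front}|)$. So the preceding step was a straight shift in the same direction.

Number the three edges $\{1,2\},\{3,4\},\{5,6\}$, and write $t^{j-1}=(t_1,t_2)$ and $t^j=(t_3,t_4)$. By induction $R|t_1|$, $|t_2|$ and $R|v_{j-2}|_{j-1}$ are all $O(|t_3|)$. Expanding $t_4$ therefore gives $Rt_2=t_4+O(|t_3|)$. Hence $y_i=\phi_i(v_j)$ satisfies
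$$y_5=Rt_3+\nu_{45}t_4+RDt_2+O(|t_3|)=Rt_3+(D+\nu_{45})t_4+O(|t_3|),$$
$$y_6=Rt_4+RDt_3+O(|t_4|).$$
Up to relative errors $O(1/R)$ these are positive combinations of $t_3$ and $t_4$. In each, $t_3$ contributes a fraction at least $R^{-1/2}$. Their angle is thus at most $(1-cR^{-1/2})/B+O(1/R)\le1/B$. Applying $m_{j+1}$ does not increase the angle or decrease the moduli.

Since $R^{1/8}\le\rho\le2\sqrt R$, the same formulas give
$$|y_5|\ge R|t_3|+\tfrac D2|t_4|,\qquad|t_4|+\tfrac D2|t_3|\le|y_6|/R\le|t_4|+(D+\tfrac12)|t_3|.$$
This proves (6). It also gives
$$\frac{M_{j+1}}{\mu_{j+1}}\le\frac{|y_6|}{|y_5|}+1\le\frac{\rho+D+2}{1+D\rho/(2R)}\le2\sqrt R.$$
After clearing denominators the last inequality is linear in $\rho$, and it holds at $\rho=0$ and at $\rho=2\sqrt R$. ∎

For each representative cell $\sigma_1$ choose the *standard input* $v_0$ so that $|v_0|\le C_0$ and, for $i\in\sigma_1$, the value $\phi_i(v_0)$ is $R$ if $i$ is even and $RB$ if $i$ is odd. This is possible by (C1). Lemma 2.3 applies, and gives $\|p\|\ge M_k/C_0$.

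**Lemma 2.4.** *For the standard inputs and large $R$,*
$$\sum_{\rm blocks}e^{k/R}\big(\Delta(p)/M_k^2\big)^{5/2}\le C_0B^{-3/2}.$$

*Proof.* We assign a number $d_j$ to the step $f_j\to f_{j+1}$.

- For a degenerate step put $d_j=CR^{-1/2}$.
- For a shift put $d_j=1$.
- For a jump, let $i$ be the odd vertex of $\sigma_{j+1}$. If $\sigma_j$ contains an endpoint of $J_i$, call the jump *outer* and put $d_j=C_0B$. Otherwise call it *inner* and put $d_j=3D^{2L-6}$, where $L\ge3$ is the distance between the midpoints of the two edges.

By (C2), $|\det(m_{j+1}N_j)|\le d_j$ for shifts and jumps. Put $d_0=C_0B$ if $\sigma_1$ is an edge, and $d_0=CR^{-1/2}$ if it is a vertex.

**Claim:** $\Delta(p)\le e^{C'k/R}R^{2k}d_0\cdots d_{k-1}$.

*Proof of Claim:* Suppose first that $\sigma_1$ is an edge and that no step is degenerate. In the norms $|\cdot|_j$ we have $\wedge^4_{\mathbb C}(f_j/R)=\alpha_j\otimes\beta_j+O(1/R)$. Here $|\alpha_j|\le C_0$, $|\beta_j|\le C_0B^2$, and $|\beta_{j+1}(\alpha_j)|=\det(m_{j+1}N_j)^2\le d_j^2$, with $d_j\ge1$.

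By induction, the first $j$ factors send a unit vector to $\alpha_jq_j+e_j$ with $|q_j|\le A_j$ and $|e_j|=O(A_j/R)$, where $A_1=C_0B^2$ and $A_{j+1}=A_jd_j^2(1+O(1/R))$. This proves the claim in this case.

At a degenerate step the leading term of $f_{j+1}f_j$ has rank one. So $\Delta(f_{j+1}f_j)=O(R^3)$ in the local norms, instead of $O(R^4)$. Similarly $\Delta(f_1)=O(R)$ if $\sigma_1$ is a vertex. We can select at least half of these events so that they involve disjoint factors. Cut the product around the selected factors and at all other degenerate steps, and apply the first case to the remaining pieces. By submultiplicativity we gain $R^{-1/2}$ and lose a bounded factor for each event. □

Give a step the weight $w=e^{C''/R}(R^2d_j)^{5/2}$, where $C''=1+5C'/2$, and define the initial weight in the same way from $d_0$. By the Claim, the product of the weights of a block is at least $e^{k/R}\Delta(p)^{5/2}$.

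For $t=t^j$, let $t_e$ and $t_o$ be the moduli of its even and odd coordinates, both taken to be $|t|$ if $\sigma_j$ is a vertex. Write $\mu=\mu_j$, $M=M_j$ and
$$\zeta=\frac\mu M,\qquad\chi=\frac{D\zeta}{1+D\zeta}\ge\frac\zeta2,\qquad P_1=\frac1{t_et_o^4},\qquad P_2=\frac{R^{-1/4}}{\mu^{9/2}M^{1/2}},\qquad P=P_1+P_2.$$
Both $P_1$ and $P_2$ decrease in each modulus. Also $\zeta\ge1/(2\sqrt R)$ and
$$\zeta P_1=M^{-2}t_o^{-3}\ge M^{-5}.\tag{7}$$

**Claim:** Summing over all possible next steps, with new values $P'$, we have $\sum wP'\le P-M^{-5}/16$.

*Proof of Claim:* There are at most $C_*$ next steps. By (5), the new moduli are at least $R/2$ times the result of applying $m_{j+1}N_j$ to the old moduli.

For a degenerate step this gives $wP'=O(R^{-5/4}\mu^{-5})$. This is $o(\chi P)$, because $\zeta P_2=R^{-1/4}\zeta^{3/2}\mu^{-5}\ge\mu^{-5}/(3R)$. If $\sigma_j$ is a vertex there are no other steps.

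If $\sigma_j$ is an edge, choose a direction in which its front coordinate has modulus $M$. Call the straight shift in that direction the *main step*. Its new moduli are at least $(1-o(\zeta))R\mu$ and $(1-o(\zeta))RM(1+D\zeta/2)$. This follows from (6) if the shift is long, and from (5) otherwise. A shift preserves the parities of back and front. So for $D\ge2$ the main step satisfies
$$wP'\le(1+o(\zeta))(1+D\zeta/2)^{-1/2}P\le\big(1-\chi/6+o(\chi)\big)P.$$

For every remaining step both new moduli are at least $RM/2$, so $wP_2'=O(R^{-1/4}M^{-5})=o(\chi P)$. We bound $wP_1'$ in each case using (7).

- For another shift in the main direction, both moduli are at least $RM(1+D\zeta)/2$. So $wP_1'\le C_*\chi P/D$.
- For a shift in the opposite direction, the moduli are at least $RM/2$ and $RDM/2$. The same bound follows.
- For an inner jump, they are at least $RD^{L-3}M/2$ and $RD^{L-2}M/2$. So $wP_1'\le C_*D^{5L-15}D^{14-5L}M^{-5}\le C_*\chi P/D$.
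- For an outer jump, the even and odd moduli are at least $R(t_e+t_o)/2$ and $R(t_e+Bt_o)/2$. So
$$wP_1'\le\frac{C_0B^{5/2}}{(t_e+t_o)(t_e+Bt_o)^4}\le\frac{C_0B^{-1/2}}{M^2t_o^3}\le2C_0B^{-1/2}\chi P.$$

Choosing $D$, then $B$, then $R$ large, the total is at most $(1-\chi/8)P$. Now apply (7). □

Summing the second Claim over blocks of each length and telescoping, the sum in the lemma is at most $16\sum wP(t^1)$, taken over the finitely many choices of $f_1$. If $\sigma_1$ is an edge, then $t_e\ge R$ and $t_o\ge RB$, so the term is at most $C_0B^{5/2-4}+o(1)$. If $\sigma_1$ is a vertex, the term is $o(1)$. ∎

**Lemma 2.5.** *For the product $p$ of a block, $u_p$ is projectively close to a non-negative combination of the columns of $h_{\sigma_k}^{-1}X_km_k$, and $\eta_p$ to one of the rows of $m_1\Psi_1$. The errors tend to zero uniformly when $R\to\infty$ and then $B\to\infty$.*

*Proof.* Lemma 2.4 gives $s_2(p)\le C_0B^{-3/5}M_k$. So $u_p$ is close to the direction of $pv_0$, and the first assertion follows from Lemma 2.3.

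Let $i\in\sigma_k$ carry the largest coordinate of $t^k$ for the standard input. Choose a covector $\lambda$, bounded by $C_0$ in the norm $|\cdot|_k$, with $\lambda(X_kt)=t_i$. Put $L=\lambda f_k\cdots f_1$. Then $|L|\ge M_k/C_0$, so $L$ is projectively within $C_0B^{-3/5}$ of $\eta_p$.

Put $T=m_1\Psi_1$. Let $\Omega$ be the open set of vectors $v$ for which no non-trivial non-negative combination of the coordinates of $Tv$ vanishes.

**Claim:** If $K\subset\Omega$ is compact and $R$ is large, then $L$ has no zero in $K$, for any block starting with $f_1$.

*Proof of Claim:* Use $v\in K$ as input. For fixed $j$, the vector $R^{-j}t^j$ converges uniformly to $(m_jN_{j-1})\cdots(m_2N_1)Tv$. The coordinates of these limits are non-zero, and they lie in a sector whose angle is bounded away from $\pi$.

The ratio of their moduli is $O(j)$: a straight shift raises it by at most a bounded amount, and after any other step it is bounded. By (3), the $j$-th step therefore multiplies the angle by at most $1-c/j$. So there is $j_0$, independent of $R$ and of the block, at which the limiting angle is less than $1/(2B)$.

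If $k>j_0$, apply Lemma 2.3 to the tail of the block starting at $f_{j_0}$, with input $R^{1-j_0}v_{j_0-1}$. If $k\le j_0$, use the limit directly. In both cases $|v_{k-1}|_k=o(\mu_k)$, so $L(v)=t_i^k+\lambda(v_{k-1})\ne0$. □

Let $L_\infty$ be any limit of the covectors $L/|L|$ as $R\to\infty$, with $f_1$ fixed. It has no zero in $\Omega$, since nearby covectors would have nearby zeros. If $T$ has rank one, it follows that $\ker L_\infty=\ker T$. If $T$ has rank two, then $T(\ker L_\infty)$ is a line on which a non-trivial non-negative combination of the coordinates vanishes. In both cases $L_\infty$ is a multiple of a non-negative combination of the rows of $T$. ∎

*Proof of Proposition 2.2.* Let $\sigma,\sigma'$ be representative cells, and let $x\in\mathcal C_\sigma$ and $\eta\in\mathcal C_{\sigma'}^*$ have norm one. By (C3) and compactness there is $c>0$, independent of $B$ and $R$, such that
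$$|\gamma x|,|\eta\gamma|\ge c\|\gamma\|\ \text{ for all }\gamma,\qquad|\eta(\gamma x)|\ge c\|\gamma\|\ \text{ if }(\gamma\sigma,\sigma')\text{ is far}.\tag{8}$$

Let $\mathcal P$ be the family of products of blocks. Cut $f_k\cdots f_1\gamma$ at the far pairs, and translate each piece so that it starts at a representative cell. This writes the element as an alternating product of elements of $\Gamma$ and $\mathcal P$. By (8) and Lemma 2.5, the product is admissible with constant $c/2$.

A block with $k$ terms has a product of word length $O(k)$. So Lemma 2.4 supplies the sum required in Lemma 1.4, with $\delta=C_0B^{-3/2}$. All the assertions now follow from Lemmas 1.4 and 2.5 and (8). ∎

## 3. Construction of the Example

We build two chains. The first puts an element of order three in the normal closure of a given element. The second will be used to make two given reflections conjugate.

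**Proposition 3.1.** *Let $\Gamma$ be sparse and let $\mathcal F$ be a finite family of clean subgroups. In each case below there are reflections which generate, together with $\Gamma$, a sparse group $\Gamma'$ in which the members of $\mathcal F$ are clean, and which have the stated properties.*

*(A) Let $w\in\Gamma$ have centraliser $\langle w\rangle$ in $\Gamma$, and be conjugate in $G$ to $\mathrm{diag}(\lambda_1,\dots,\lambda_n)$ with $\lambda_j\in\mathbb C$ and $|\lambda_j|>10^4|\lambda_{j+1}|$. The new reflections are $r_0,r_1$. They generate a clean copy of $S_3$, and $r_1$ commutes with $wr_0w^{-1}$.*

*(B) Let $a\ne b$ be clean reflections of $\Gamma$. The new reflections are $r_0,\dots,r_{40}$. Each $r_ir_{i+1}$ has order three, and $\langle a,r_0\rangle$ and $\langle b,r_{40}\rangle$ are clean copies of $(\mathbb Z/2)^2$.*

*Proof.* In both cases we first choose the vectors $x_k$. We then prescribe the covectors at $i$ on a subspace $U_i$, spanned by the $x_k$ with $k$ in a finite set $K_i$. The *standard values* at a vertex $k$ at distance $d$ from $i$ are as follows.

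- For $i$ even and $d\le5$: $\bar\psi_i(x_k)$ is $0$ if $d\le1$, and $D^{d-2}$ otherwise.
- For $i$ odd and $d\le4$: $\bar\psi_i(x_k)$ is $1$ if $d=4$, and $0$ otherwise. Also $\psi_i'(x_k)$ is $D^{d-2}$ if $d=2,3$, and $0$ otherwise.
- For all $i$: $\psi_i''(x_i)=-2$, and $\psi_i''(x_k)=\nu_{ik}$ if $d=1$.

We will arrange three conditions.

**(G1)** Each $U_i$ misses $\Lambda$, and no element of $\Lambda^*$ has a zero in any $\mathcal C_\sigma$.

**(G2)** A vector of $\mathcal C_\sigma$ lies in $U_i$ only if every vertex occurring in it belongs to $K_i$.

**(G3)** For $k\in K_i\setminus Z_i$, the prescribed value $\bar\psi_i(x_k)$ is positive.

These imply (C3) for a generic extension of the $\bar\psi_i$, chosen independently on the orbits of vertices. To see this, consider $\sum_{i\in\sigma'}s_i\bar\psi_i(x)$, where $s_i\ge0$ and $\sum s_i=1$, and where $[x]\in\Lambda$ or $x\in\mathcal C_\sigma$ with $(\sigma,\sigma')$ far. The vertices of $\sigma'$ lie in different orbits. If $x\notin U_i$ for some $i$ with $s_i>0$, the sum has real rank four as a function of the extensions. Otherwise it is positive, by (G1)–(G3). The parameters $(s,[x])$ have dimension at most $1+5/2<4$, so Lemma 1.3 applies.

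**The chain for (A).** Take two free orbits of vertices, generated by an even vertex $0$ and an odd vertex $1$, and put $i+2=w\cdot i$. The edges are the translates of $\{0,1\}$, with label $1$, and of $\{1,2\}$, with label $0$. Put $K_i=J_i=[i-4,i+4]$ for odd $i$, and $K_i=[i-5,i+5]$ for even $i$. Choose $x_0,x_1$ generically.

Every minor of size at most seven of the matrix $(\lambda_j^l)_{j\le n,\,l\in\mathbb Z}$ is non-zero, because one term of its expansion exceeds each of the others by a factor $10^4>7!$. So a map $x\mapsto\sum_lw^lxq_l$, with at most seven coefficients $q_l\in\mathbb H$ not all zero, is non-zero on at least $n-6$ coordinate lines. It therefore has real rank at least $n-6\ge94$.

By Lemma 1.3, for generic $x$ any seven of the vectors $w^lx$ are independent modulo any given subspace of dimension at most twelve. In particular the $x_k$ with $k\in K_i$ are independent, and we prescribe the standard values. This gives (C1), (C2) and (G3). Lemmas 1.2 and 1.3 give (G1).

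**Claim:** If $k\notin K_i$, then generically $x_k\notin U_i$.

*Proof of Claim:* Write $x_k=\gamma x_\tau$ with $\tau\in\{0,1\}$. This is a rank condition, so if the claim fails then $x_k\in U_i$ generically. Since $x_{1-\tau}$ is chosen independently, we get $\gamma x=\sum_lw^lx\,q_l(x)$ for generic $x$, where $l$ ranges over the integers with $\tau+2l\in K_i$.

Comparing $x$, $x'$ and $x+x'$ shows that the $q_l$ are constant. Hence $\gamma$ commutes with $w$, and so it is a power of $w$. Independence of seven vectors $w^lx$ now forces $k\in K_i$. □

Replacing $x_\tau$ by $x_\tau q$, with $q\in\mathbb H^\times$, changes neither $U_i$ nor the vector at a vertex $k'$ adjacent to $k$. If $x_k\notin U_i$, then $x_kq+sx_{k'}\in U_i$ for some real $s$ only when $q$ lies on a certain real affine line. By Fubini's theorem, (G2) holds generically.

**The chain for (B).** Take a path with vertices $0,\dots,40$ and all labels $1$. Form $I$ from its $\Gamma$-translates, giving the two ends the stabilisers $\langle a\rangle$ and $\langle b\rangle$, and all other vertices trivial stabilisers. We describe the data near $0$; the data near $40$ are symmetric. Write $-k=a\cdot k$.

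Choose $x_k^\circ$ generically, in $\ker\phi_a$ for $k\le9$ and in $V$ for $10\le k\le30$. Put $x_k=x_k^\circ-\frac12D^{k-1}x_a$ for $1\le k\le9$, and $x_k=x_k^\circ$ for the other $k\le30$. Then
$$x_{-k}=x_k+D^{k-1}x_a\qquad(1\le k\le9).\tag{9}$$
Put $J_1=[-5,5]$, and $J_i=[i-4,i+4]$ for odd $i$ with $3\le i\le37$.

For $0\le i\le20$, let $K_i^+$ be the set of $k\ge0$ within distance $5$ of $i$ if $i$ is even, and within distance $4$ if $i$ is odd. Prescribe the standard values there. For $i\ge5$ put $K_i=K_i^+$. For $i\le4$ put $K_i=K_i^+\cup-K_i^+$, so that $x_a\in U_i$, and prescribe also
$$\big(\bar\psi_i(x_a)\big)_{i=0}^4=(0,0,D,1,D^3),\qquad\psi_1'(x_a)=1,\qquad\psi_3'(x_a)=\psi_0''(x_a)=0.$$
The data at $0$ are then $a$-invariant. By (9), for $k\ge1$ in $K_i^+$ we have
$$\psi_0(x_{-k})=\psi_0(x_k),\qquad\psi_i(x_{-k})=\psi_i(x_k)+D^{i+k-2}\ \ (i=1,2,4),\qquad\psi_3(x_{-k})=\psi_3(x_k)+BD^{k-1}.$$
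Conditions (C1), (C2) and (G3) follow. The two non-standard endpoint values are $\psi_1(x_{-5})=B+D^4$ and $\psi_3(x_{-1})=B+1$. Since $a$ and $b$ are clean, $x_a,x_b\notin\Lambda$ and $\phi_a,\phi_b\notin\Lambda^*$. So Lemmas 1.2 and 1.3 give (G1).

For (G2), put $U_i^+=U_i+x_a\mathbb H$. It is spanned by $x_a$ and the $x_k^\circ$ with $k\in K_i^+$. The $x_k^\circ$ are chosen independently. So $\gamma x_k^\circ\in U_i^+$ can hold generically only if $k\in K_i^+$ and $\gamma x\in x\mathbb H+x_a\mathbb H$ for all $x\in\ker\phi_a$. As $a$ is clean, this forces $\gamma\in\langle a\rangle$.

Rescaling $x_k^\circ$ by a quaternion as in (A), we conclude that a vector of $\mathcal C_\sigma\cap U_i^+$ involves only vertices of $\pm K_i^+$. This proves (G2) for $i\le4$. For $i\ge5$ we have $0\notin K_i^+$ and $x_a\notin U_i$. A vector $\sum s_kx_{-k}\in\mathcal C_\sigma$, with $k\in K_i^+$, is congruent to $x_a\sum s_k\phi_a(x_k)$ modulo $U_i$. This is non-zero, because each $\phi_a(x_k)$ is positive or generic. So (G2) holds for all $i$.

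**Cleanness.** In both cases Proposition 2.2 shows that $\Gamma'$ is sparse. By (8), the directions in the cones $\mathcal C_\sigma$ form a compact set together with $\Lambda$, and likewise for the $\mathcal C_\sigma^*$ and $\Lambda^*$. For $E\in\mathcal F$ these two compact sets generically miss $V_E$ and $V_E^*$. So $E$ stays clean, by Proposition 2.2 and Lemma 1.6(a).

Now put $F=\langle r_0,r_1\rangle$ and $S=\{0,1\}$ in case (A), and $F=\langle a,r_0\rangle$ and $S=\{0\}$ in case (B). The group $\langle b,r_{40}\rangle$ is treated symmetrically. As $R\to\infty$ and then $B\to\infty$, the space $V_F^*$ tends to $Y=\mathrm{span}(\bar\psi_0,\bar\psi_1)$ in case (A), and to $Y=\mathrm{span}(\bar\psi_0,\phi_a)$ in case (B). In a non-trivial double coset of $F$, choose an element $\omega\gamma$ with $\omega$ of least length.

If $\omega=1$, then $\gamma\cdot0$ is an even vertex other than $0$. So $|\bar\psi_0(\gamma x_0)|\ge c\|\gamma\|$ by (8). The covector $\bar\psi_0$ vanishes on $V_F$, which contains $x_0$, and $x_0$ is within $O(1/R)$ of $V^F$. Hence Lemma 1.6(b) applies.

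Suppose that $\omega\ne1$. By minimality no reduced word for $\omega$ begins with $r_i$ or ends with $r_{\gamma i}$, for $i\in S$. Use Proposition 2.2 and the list of matrices $m$. They show that $u_{\omega\gamma}$ and $\eta_{\omega\gamma}$ are close to elements of cones $\mathcal C_\sigma$ and $\mathcal C_{\sigma'}^*$ in which the vertices outside $S$ carry at least half of the total coefficient. For the covector we also use that an edge with label $1$ leaving $S$ ends at an odd vertex, so that the factor $B$ only increases this proportion.

By compactness and Lemma 1.6(a), it remains to check that these elements, and $\Lambda$ and $\Lambda^*$, miss $V_F$ and $Y$ respectively.

For vectors, note that $V_F\subset U_0$. By (G1) and (G2) only vertices of $K_0$ need be considered. In case (A) their vectors are independent. In case (B) we use (9) and the independence of $x_a,x_0,\dots,x_5$.

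For covectors, note that $Y$ annihilates $x_0$. By (C3) only vertices $i$ with $|i|\le4$ need be considered. In case (A) these nine $\bar\psi_i$ are generically independent, by Lemma 1.3: a non-trivial combination of them has real rank at least $94-44>36$ as a function of the extensions. In case (B), $\phi_a,\bar\psi_0,\dots,\bar\psi_4$ are generically independent and $\bar\psi_{-i}\equiv\bar\psi_i$ modulo $\phi_a$. ∎

Call a group *good* if it is sparse, Zariski dense in $G$, and generated by finitely many clean reflections that are all conjugate in it.

**Lemma 3.2.** *Every Zariski dense sparse group generated by finitely many clean reflections lies in a good group. Moreover, good groups exist.*

*Proof.* Let $a,b$ be non-conjugate generators. Apply Proposition 3.1(B). Then apply Proposition 1.7 twice, to embed $\langle a,r_0\rangle$ and $\langle b,r_{40}\rangle$ in copies of $S_4$. At each stage we keep the old generators, and the subgroups still to be used, clean. Now $a,r_0,\dots,r_{40},b$ are conjugate, and all new generators can be taken conjugate to $a$. The number of conjugacy classes of generators has dropped, so the first assertion follows by induction.

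For existence, start from the trivial group and apply Proposition 1.7 repeatedly with $F=1$, keeping all generators clean. After two steps the group is infinite. The reflections (2) available at any step are Zariski dense in the set of all reflections, since $v$ is generic, $\psi'$ is arbitrary with $\psi'(v)=1$, and $R$ is any large number.

Let $H$ be the identity component of the current Zariski closure. If $H\neq G$, then $H$ is not normal in $G$. Reflections generate $G$, so we can choose the next reflection outside the normaliser of $H$. This increases $\dim H$. After finitely many steps the group is Zariski dense, and the first assertion applies. ∎

**Lemma 3.3.** *Let $\Gamma$ be good and $1\ne g\in\Gamma$. There is a good group $\Gamma'\supset\Gamma$ that is normally generated by $g$.*

*Proof.* Since $-1\notin\Gamma$, the normal closure $N$ of $g$ in $\Gamma$ is Zariski dense. Every Zariski dense subgroup contains an $\mathbb R$-regular element [BL, Pr]. So $N$ contains an element $\gamma$ which, in some basis, is diagonal with complex entries $z_1,\dots,z_n$ of strictly decreasing modulus.

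Use Proposition 1.7 to form $\Gamma*\langle r\rangle$. By Zariski density, choose $1\ne\gamma'\in N$ such that all upper left square blocks of $r\gamma'r$ in this basis are invertible. Put $w=\gamma^lr\gamma'r$.

As $l\to\infty$, the map $|z_1\cdots z_j|^{-2l}\wedge^{2j}_{\mathbb C}w$ converges to a map of rank one with non-zero trace. So the product of the $j$ largest eigenvalue moduli of $w$ is comparable to $|z_1\cdots z_j|^l$, and the ratios of consecutive moduli tend to infinity.

For large $l$ we have $\gamma^l\ne\gamma'$. Then $w$ is cyclically reduced of length four and is not a proper power, so its centraliser in the free product is $\langle w\rangle$.

We can therefore apply Proposition 3.1(A) to $w$. Next use Proposition 1.7 to embed $\langle r_0,r_1\rangle$ in a copy of $2.J_2$, which is generated by conjugates of $r_0$. We keep the old generators, $r$ and $r_0$ clean throughout. By Lemma 3.2 the resulting group lies in a good group $\Gamma'$.

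Consider the quotient of $\Gamma'$ by the normal closure of $g$. There $w=1$, so $r_0$ and $r_1$ commute. As $(r_0r_1)^3=1$, we get $r_0r_1=1$. This element normally generates $2.J_2$, so $r_0=1$. By construction $\Gamma'$ is generated by conjugates of $r_0$, so the quotient is trivial. ∎

We can now prove the theorem stated in the Introduction.

**Theorem 3.4.** *For $n\ge100$ the group $\mathrm{SL}_n(\mathbb H)$ contains a Zariski dense discrete subgroup that is infinite and simple. Hence $\mathrm{SL}_N(\mathbb R)$ contains an infinite simple discrete subgroup for every $N\ge400$.*

*Proof.* By Lemmas 3.2 and 3.3 and a diagonal enumeration, there are good groups $\Gamma_0\subset\Gamma_1\subset\cdots$ such that every non-trivial element of $\Gamma_\infty=\bigcup\Gamma_j$ normally generates $\Gamma_j$ for infinitely many $j$. Thus $\Gamma_\infty$ is simple. It is Zariski dense, and hence infinite.

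The Lie algebra of the closure of $\Gamma_\infty$ is normalised by a Zariski dense group, so it is an ideal. Therefore $\Gamma_\infty$ is discrete or dense.

By the Zassenhaus lemma [Ra, Theorem 8.16], there is a neighbourhood $U$ of the identity such that the elements of any discrete subgroup that lie in $U$ belong to a connected nilpotent subgroup. Each $\Gamma_j$ is discrete, so $\Gamma_\infty\cap U$ generates a nilpotent group of class at most $\dim G$. If $\Gamma_\infty$ were dense, this nilpotent group would be dense in the connected group $G$, which is impossible. So $\Gamma_\infty$ is discrete.

Finally, $\mathrm{SL}_{100}(\mathbb H)$ is a closed subgroup of $\mathrm{SL}_N(\mathbb R)$ for every $N\ge400$. ∎

## References

[BL] Y. Benoist and F. Labourie, *Sur les difféomorphismes d'Anosov affines à feuilletages stable et instable différentiables*, Invent. Math. 111 (1993).

[BPS] J. Bochi, R. Potrie and A. Sambarino, *Anosov representations and dominated splittings*, J. Eur. Math. Soc. 21 (2019).

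[BST] G. Bellamy, J. Schmitt and U. Thiel, *On parabolic subgroups of symplectic reflection groups*, arXiv:2112.01268.

[Co] A. M. Cohen, *Finite quaternionic reflection groups*, J. Algebra 64 (1980).

[CS] T. Cremaschi and J. Souto, *Discrete groups without finite quotients*, Topology Appl. 248 (2018).

[DGO] F. Dahmani, V. Guirardel and D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).

[DH] S. Dey and S. Hurtado, *Remarks on discrete subgroups with full limit sets in higher rank Lie groups*, arXiv:2405.10209.

[KLP] M. Kapovich, B. Leeb and J. Porti, *A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings*, Geom. Topol. 22 (2018).

[Ma] G. A. Margulis, *Discrete subgroups of semisimple Lie groups*, Springer, 1991.

[Pr] G. Prasad, *$\mathbb R$-regular elements in Zariski-dense subgroups*, Quart. J. Math. 45 (1994).

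[PSW] M. B. Pozzetti, A. Sambarino and A. Wienhard, *Conformality for a robust class of non-conformal attractors*, J. Reine Angew. Math. 774 (2021).

[Ra] M. S. Raghunathan, *Discrete subgroups of Lie groups*, Springer, 1972.

[Ti] J. Tits, *Free subgroups in linear groups*, J. Algebra 20 (1972).

[Vi] È. B. Vinberg, *Discrete linear groups generated by reflections*, Math. USSR-Izv. 5 (1971).

[Wi] R. A. Wilson, *The geometry of the Hall–Janko group as a quaternionic reflection group*, Geom. Dedicata 20 (1986).
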